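# Recovering the Liouville quantum gravity metric using Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We start the Ricci flow with the area measure of a Liouville quantum gravity surface, for any $\gamma\in(0,2)$. We prove that the Riemannian distance at time $t$, multiplied by an exact power of $t$, converges almost surely as $t\downarrow0$ to a constant multiple of the Liouville quantum gravity metric. In particular there is a smooth Ricci flow on $S^2$ that, up to scaling, begins at the Brownian sphere and ends at the round sphere. The theory also gives Ricci flows that are expanding solitons in law, one of which has the Brownian plane as its asymptotic cone.

## 1. Introduction

Let $\mu$ be a nontrivial nonatomic Radon measure on a Riemann surface $M$. Topping and Yin [TY1, TY2] proved that there is exactly one complete conformal Ricci flow $g(t)$ whose volume measure $\mu_{g(t)}$ converges weakly to $\mu$ as $t\downarrow0$. The data contains no distance function, but the flow supplies one at every positive time. This invites the question:

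> *If $\mu$ is the area measure of a fractal surface, can the distance function of that surface be read off from $d_{g(t)}$ as $t\downarrow 0$?*

In a chart we write $g(t)=u(t)|dz|^2$, so that $u_t=\Delta\log u$.

Distances are known to converge for compact Alexandrov surfaces [Ri], and for compact surfaces of bounded integral curvature without cusps [FR]. In those cases $\mu$ is absolutely continuous and the limit is two-dimensional. For singular measures the evidence is less encouraging: the example in [TY1, Theorem 1.5] shows that the limit of $d_{g(t)}$ can ignore the singular part of $\mu$ altogether.

We show that the answer is yes for the canonical random fractal surfaces, those of Liouville quantum gravity (LQG). Let $h$ be the whole-plane Gaussian free field, normalised to have average zero on the unit circle, and fix $\gamma\in(0,2)$. The formal metric $e^{\gamma h}|dz|^2$ has an area measure $\mu_h$ [DS], which is nonatomic and purely singular. It also has a distance function $D_h$ [DDDF, GM], whose Hausdorff dimension is a constant $d_\gamma>2$.

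**Theorem 1.1 (Main convergence theorem).** *For each $\gamma\in(0,2)$ there is a deterministic constant $\kappa\in(0,\infty)$ with the following property. If $g(t)$ is the complete conformal Ricci flow on $\mathbb C$ starting with $\mu_h$, then almost surely*
$$t^{\frac1{d_\gamma}-\frac12}\,d_{g(t)}\longrightarrow\kappa D_h\qquad\text{locally uniformly on }\mathbb C\times\mathbb C\text{ as }t\downarrow0 .$$

Thus $D_h$, and with it $d_\gamma$, can be computed from the measure and the conformal structure by solving a deterministic PDE. The formula involves no coordinates, no mollifier and no free field. The normalisation is an exact power of $t$, although we do not determine $\kappa$.

The same formula holds on other surfaces. Consider a random triple $(M,\mu,D)$, where $D$ is a length metric inducing the topology of $M$. We call it *locally $\gamma$-Liouville* if the following holds for every set $\Omega$ of fields that has full probability for $h$: almost surely, each point of $M$ has a chart in which $\mu$ and the lengths of paths are those of $h'+f$, for some $h'\in\Omega$ and some continuous $f$. This includes the quantum sphere and the $\gamma$-quantum cone of [DMS].

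**Theorem 1.2 (General surfaces).** *If $(M,\mu,D)$ is locally $\gamma$-Liouville and $D$ is complete, then almost surely the complete conformal Ricci flow starting with $\mu$ satisfies $t^{1/d_\gamma-1/2}d_{g(t)}\to\kappa D$ locally uniformly as $t\downarrow0$.*

For $\gamma=\sqrt{8/3}$ we have $d_\gamma=4$, and the unit area quantum sphere is the Brownian sphere, the scaling limit of uniform random triangulations [MS, GM].

**Corollary 1.3 (Ricci flow from the Brownian sphere).** *Let $(S^2,D,\mu)$ be the unit area Brownian sphere, with the conformal structure of [MS]. Let $g(t)$, $t\in(0,\frac1{8\pi})$, be the Ricci flow starting with $\mu$. Almost surely, $t^{-1/4}d_{g(t)}$ converges uniformly to a deterministic positive multiple of $D$ as $t\downarrow0$, and $(1-8\pi t)^{-1}g(t)$ converges to a round metric as $t\uparrow\frac1{8\pi}$.*

In [TY1], self-similar measures were used to construct expanding solitons. Measures that are self-similar only in law give the following.

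**Corollary 1.4 (Expanding solitons in law).** *Let $(\mathbb C,\mu,D,0)$ be the $\gamma$-quantum cone, and let $g(t)$ be the Ricci flow starting with $\mu$. The law of the pointed Riemannian surface $(\mathbb C,g(t)/t,0)$ does not depend on $t$. As $R\to\infty$,*
$$(\mathbb C,\ R^{-1}d_{g(1)},\ R^{-d_\gamma}\mu_{g(1)},\ 0)\longrightarrow(\mathbb C,\kappa D,\mu,0)$$
*in law, in the pointed measured Gromov–Hausdorff sense.*

For $\gamma=\sqrt{8/3}$ the limit is the Brownian plane.

There are two obstacles to proving Theorem 1.1. The first is that the flow depends on the whole of $\mu$, with infinite speed of propagation. We handle this with a deterministic result. Say that $\mu$ is of *polynomial type* on an open set if, locally in charts, there are exponents $0<a<b$ such that $r^b\le\mu(B_r(z))\le r^a$ for all small $r$, uniformly in $z$.

**Theorem 1.5 (Asymptotic locality).** *Let $g_1(t)$ and $g_2(t)$ be complete conformal Ricci flows, starting with nonatomic Radon measures, on two Riemann surfaces that share an open set $V$. Suppose that the measures agree on $V$ and are of polynomial type there. Then $g_1(t)/g_2(t)\to1$ locally uniformly on $V$ as $t\downarrow0$.*

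The second obstacle is that adding a constant to $h$ changes the time at which we observe the flow. A subsequential limit of the distances therefore has no evident Weyl scaling, and the axiomatic characterisation of $D_h$ in [GM] cannot be applied to it. We compare with $D_h$ directly instead. In Section 4 we show that a Lipschitz comparison on one window of times propagates to all smaller times with a summable loss. In Section 5 we show that the optimal upper and lower constants agree.

Theorem 1.1 connects with several other approximations of $D_h$. The original construction [DDDF, GM] mollifies the field in a fixed coordinate and normalises by a median, and Devlin [De] proved that this converges almost surely. Ding and Dunlap [DD] proved tightness for a graph distance built from $\mu_h$. Budd and Curien [BC] obtained the Brownian sphere as a limit in law of random punctured hyperbolic surfaces.

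Some of our methods come from that literature. Comparing two metrics by covering paths with good annuli is an idea from [GM, DG1, De]. The use of optimal bi-Lipschitz constants, and of bump functions that force a geodesic through a shortcut, is due to Gwynne and Miller [GM]. Counting such modifications is an idea of Ding and Gwynne [DG2], which we use in a weighted form.

## 2. Pointwise a priori bounds for Ricci flows from measures

### 2.1. Upper and lower bounds for the conformal factors

We recall what we need from the existing theory.

**Theorem 2.1 ([TY1, TY2]).** *The complete flow $g(t)=u(t)|dz|^2$ starting with $\mu$ has the following properties.*

1. *It exists for all time if $M$ is hyperbolic. On $\mathbb C$ and on $S^2$ its area is $\mu(M)-4\pi t$ and $\mu(M)-8\pi t$ respectively, and it exists while this is positive.*
2. *Any conformal Ricci flow on $M$, complete or not, that starts with a measure $\nu\le\mu$ exists no longer than $g(t)$ and lies below it.*
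3. *The function $u/t$ is nonincreasing in $t$.*
4. *If $\mu(\overline{B_{2r}(z)})\le t$, then $u(t)\le Ct/r^2$ on $B_r(z)$, with $C$ universal.*
5. *If $u\le M_0$ on $\overline{B_{2r}(z)}\times[1,2]$ and $u(z,2)\ge m_0>0$, then $u(\cdot,1)\ge\varepsilon(M_0,m_0,r)>0$ on $B_r(z)$.*

Parts 1–3 are Theorems 1.1 and 1.2 and Remark 2.5 of [TY2]. Part 4 is [TY1, Theorem 2.1], applied from a small positive time. Part 5 is [TY1, Corollary 2.5].

**Lemma 2.2.** *Suppose $B_{500r}(z)\subset M\subset S^2$, and that every disc of radius $r$ in $B_{500r}(z)$ has measure at least $t$. Then $u(z,t)\ge\varepsilon t/r^2$, with $\varepsilon>0$ universal.*

*Proof.* By scaling, assume $z=0$ and $r=t=1$. Choose $\nu\le\mu$ that gives mass one to each of the discs $B_1(4k)$, $1\le k\le100$, and no mass elsewhere. Let $\tilde u$ be the flow on $S^2$ starting with $\nu$. It exists beyond time 2.

On $S^2\setminus\overline{B_{500}}$ this flow lies below $2t$ times the hyperbolic metric. Hence at time 2 the area outside $B_{1000}$ is at most $16\pi/3$, and the area inside is at least $100-16\pi-16\pi/3>1$. This gives a universal lower bound for $\tilde u(\cdot,2)$ at some point of $B_{1000}$.

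Part 4 of Theorem 2.1, with $r=\frac12$, bounds $\tilde u$ above on $\mathbb C\times[1,2]$. Part 5 then gives $\tilde u(0,1)\ge\varepsilon$. Finally $u\ge\tilde u$ by Part 2. ∎

### 2.2. Asymptotic locality

*Proof of Theorem 1.5.* It suffices to compare each $g_i(t)$ with the complete flow on a small simply connected neighbourhood of a given point of $V$, which lies above both. By lifting to the universal cover we may assume that $g_i(t)$ lives on a subset of $S^2$. Shrinking the neighbourhood only raises its flow, so we may take it to be a round disc, normalised to be $B_3$.

Write $u\le\bar u$ for the two conformal factors. By Lemma 2.2, Part 4 of Theorem 2.1 and the polynomial type of $\mu$, there are $\beta\in(0,1)$ and $C$ such that
$$t^{1-\beta}\le u\le\bar u\le t^{-C}\qquad\text{on }B_2\text{, for small }t.\tag{2.1}$$

Let $m_r(t)=\int_{B_r}(\bar u-u)$. The initial measures agree, so $m_2(t)\to0$ as $t\downarrow 0$. For $r<r'\le2$, test the two equations against a cut-off function and use $\log x\le x-1$. This gives
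$$m_r(t)\le C\int_0^t\!\!\int_{B_{r'}}\log\frac{\bar u}{u}\le C\int_0^ts^{\beta-1}m_{r'}(s)\,ds .$$
By iteration, $m_{3/2}(t)=O(t^k)$ for every $k$. By (2.1), the same holds for $\int_{B_{3/2}}\log(\bar u/u)$.

Next we bound gradients. Put $v=\log u$, $\Gamma=|\nabla v|^2/u$ and $\Box=\partial_s-u^{-1}\Delta$. Then $\Box v=0$, so $\Box v^2=-2\Gamma$. Bochner's formula along the Ricci flow gives $\Box\Gamma=-2|\mathrm{Hess}\,v|_g^2$. For a fixed cut-off $\chi\in C_c^\infty(B_2)$ equal to 1 on $B_{3/2}$, it follows that
$$\Box(\chi^2\Gamma)\le C\Gamma/u\le C\Gamma/s .$$
Hence $(s-\frac t2)\chi^2\Gamma+C'v^2$ is a subsolution on $B_2\times[\frac t2,t]$ when $C'$ is large. The maximum principle and (2.1) give $|\nabla\log u(t)|\le t^{-C}$ on $B_{3/2}$. The same holds for $\bar u$.

So the nonnegative function $\log(\bar u/u)$ has gradient at most $2t^{-C}$ on $B_{3/2}$, and integral $O(t^k)$ for every $k$. It therefore tends to zero uniformly on $B_1$. ∎

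## 3. Multi-scale estimates for the free field

### 3.1. Background

Put $Q=\frac2\gamma+\frac\gamma2>2$ and $\xi=\gamma/d_\gamma$. We write $D=D_h$, and $\ell$ for $D$-length. The following standard facts hold almost surely.

* The measure $\mu_h$ has infinite mass, is locally determined by $h$, and satisfies $\mu_{h+f}=e^{\gamma f}\mu_h$ for continuous $f$ [DS]. It is of polynomial type with deterministic exponents. This follows by Borel–Cantelli from the bound $\mathbb E[\mu_h(B_r)^p]\le Cr^{p\gamma Q-p^2\gamma^2/2}$ of [RV], with $p=2/\gamma$ and $p=-1$.
* The metric $D$ is a length metric inducing the Euclidean topology, and its closed bounded sets are compact. Lengths of paths in an open set are determined by $h$ on that set. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$ [GM, DFGPS].
* For fixed $z$ and $r$, the pull-backs of $\mu_h$ and $D_h$ by $x\mapsto z+rx$ are the measure and metric of $h(z+r\,\cdot)+Q\log r$ [DS, GM].

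Let $h_r(z)$ be the average of $h$ over $\partial B_r(z)$, and set
$$h^{z,r}=h(z+r\,\cdot)-h_r(z),\qquad H=H(z,r)=h_r(z)+Q\log r,\qquad S=S(z,r)=e^{\xi H}.$$
The field $h^{z,r}$ has the same law as $h$. On $B_1$ the covariance of $h$ is $-\log|x-y|$. Consequently $h^{z,r}|_{B_1}$ is independent of the family of averages $h_{r'}(z')$ with $B_r(z)\subset B_{r'}(z')\subset B_1$.

We will also use the Cameron–Martin formula. For $f\in C_c^\infty(B_1)$, the law of $h+f$ has density $\exp((h,f)_\nabla-\frac12(f,f)_\nabla)$ with respect to that of $h$, where $(h,f)_\nabla=-\frac1{2\pi}\int h\Delta f$.

### 3.2. Most scales are good

Define squares $W_k=[-\frac k{20},\frac k{20}]^2$ and three square annuli
$$A_0=W_{11}\setminus\operatorname{int}W_3\ \subset\ A_1=W_{12}\setminus\operatorname{int}W_2\ \subset\ A=\operatorname{int}W_{13}\setminus W_1\ \Subset\ B_1 .$$

A *local event* is a family $\mathcal E=(\mathcal E_s)_{s\in\mathbb R}$ of events depending measurably on $h|_A$ and $s$. It has *failure probability at most $p$* if $\mathbb P[\mathcal E_s]\ge1-p$ for all $s$. Given a *level* $c\in\mathbb R$, we say that $\mathcal E$ *holds at* $(z,r)$ if $h^{z,r}\in\mathcal E_{c+H(z,r)}$.

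Put $r_j=1000^{-j}$ for $j\ge1$. The next lemma is a version of the checkerboard estimate of [GRS].

**Lemma 3.1.** *Let $w\in W_{13}$ and $|z_j-w|\le r_j/100$. Suppose $\mathcal E$ has failure probability at most $p$. Then for any level and any finite set $\mathcal J$, the probability that $\mathcal E$ fails at $(z_j,r_j)$ for all $j\in\mathcal J$ is at most $p^{|\mathcal J|/2}$.*

*Proof.* The indicator $F_j$ of failure at $(z_j,r_j)$ depends only on $h$ in the annulus $\{r_j/25\le|x-w|\le2r_j\}$. In the variable $-\log|x-w|$, these annuli are separated by gaps of at least $\log3$.

On $B_{2r_1}(w)$, split $h$ into its circle averages $\mathsf b$ about $w$ and the independent lateral part. The lateral part is a stationary Markov process in $-\log|x-w|$, whose Fourier modes are independent Ornstein–Uhlenbeck processes of rates $1,2,\dots$. By Nelson's hypercontractivity theorem [Ne], its transition operator across each gap is a contraction from $L^{4/3}$ to $L^4$.

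Condition on $\mathsf b$. Let $\Psi_j$ be the conditional expectation of $\prod_{i\in\mathcal J,\,i\ge j}F_i$ given the lateral part on $\partial B_{2r_j}(w)$. If $j'$ follows $j$ in $\mathcal J$, then Hölder's inequality and the contraction give $\|\Psi_j\|_{4/3}\le\|F_j\|_2\|\Psi_{j'}\|_{4/3}$. Therefore
$$\mathbb E\Big[\prod F_j\,\Big|\,\mathsf b\Big]\le\prod\mathbb E[F_j\,|\,\mathsf b]^{1/2}.$$
The $j$th factor depends only on $\mathsf b$ in the $j$th annulus. Given $\mathsf b$ at radii at least $2r_j$, its conditional mean is at most $p^{1/2}$, by Jensen's inequality and the independence noted in Section 3.1. Integrate the factors out, starting with the innermost. ∎

For $w\in W_{13}$, obtain $z_j(w)$ by rounding the coordinates of $w$ down to multiples of $r_j/200$. Put $H_j(w)=H(z_j(w),r_j)$.

**Lemma 3.2.** *There are positive constants $a_1,a_2,\delta,C$ depending only on $\gamma$, and for each $\alpha\in(0,1)$ there is $p(\alpha)>0$, with the following property. Suppose $\mathcal E$ has failure probability at most $p(\alpha)$, and fix a level and an integer $n\ge1$. With probability at least $1-Ce^{-\delta n}$, for all $w\in W_{13}$ and all $m\ge n$:*

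*(a) $-a_2m\le H_m(w)\le-a_1m$;*

*(b) $\mathcal E$ fails at $(z_j(w),r_j)$ for at most $\alpha m$ values of $j\le m$;*

*(c) $\sum_{j<m}(H_{j+1}(w)-H_j(w))^2\le Cm$.*

*Proof.* The point $z_m$ determines $z_1,\dots,z_m$, so there are at most $Cr_m^{-2}$ sequences to consider. For each of them the discs are nested, so $h_{r_j}(z_j)$ is a Gaussian random walk with step variance $\log1000$.

Fix $q\in(2,Q)$. The probability that $|h_{r_m}(z_m)|>q\log(1/r_m)$ is at most $2r_m^{q^2/2}$, which handles (a). For large $C$, (c) fails with probability at most $r_m^3$. By Lemma 3.1, (b) fails with probability at most $2^mp^{\alpha m/2}$, which is at most $r_m^3$ for small $p$. Now sum over sequences and over $m\ge n$. ∎

**Lemma 3.3.** *There are $p_0,\theta_0,\delta>0$ depending only on $\gamma$ with the following property. Suppose $\mathcal E$ has failure probability at most $p_0$, fix a level, and let $R$ be large. With probability at least $1-e^{-\delta R}$, for every $w\in W_{13}$ and every interval $I\subset[-6R,-R]$ of length $R/4$, there is a set of at least $\theta_0R$ indices $j$ such that:*

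* *$r_j\le e^{-\delta R}$, and $\mathcal E$ holds at $(z_j(w),r_j)$;*
* *the numbers $H_j(w)$ lie in $I$ and have distinct integer parts.*

*Proof.* Apply Lemma 3.2 with $n=\lfloor R/(2a_2)\rfloor$, and put $m=\lceil7R/a_1\rceil$. Then $H_n$ lies above $I$ and $H_m$ lies below it.

For each integer $i$ with $[i,i+1]\subset I$, take the first $j>n$ with $H_j<i+1$. Suppose that $q$ different indices arise. Each arises from at most $1+|H_j-H_{j-1}|$ integers $i$, so (c) gives
$$R/4-2\le q+\sqrt{Cqm}.$$
Hence $q\ge3\theta_0R$ for some $\theta_0(\gamma)>0$.

The corresponding $H_j$ have distinct integer parts, and all but the last lie in $I$. Choose $\alpha=\alpha(\gamma)$ with $\alpha m\le\theta_0R$, set $p_0=p(\alpha)$, and discard the indices at which $\mathcal E$ fails. ∎

## 4. Lipschitz bounds for the rescaled distances

### 4.1. Upper and lower flows

For $c\in\mathbb R$ put $t=e^{-\gamma c}$. Let $\ell_c$ and $\rho_c$ be the length and the distance of the metric $t^{2/d_\gamma-1}g(t)$. Theorem 1.1 asserts that $\rho_c\to\kappa D$ as $c\to\infty$.

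For paths in $A$, define two further lengths in the same way.

* For $\ell_c^+$, use the complete flow on $A$ starting with $\mu_h|_A$.
* For $\ell_c^-$, use the complete flow on $\mathbb C$ starting with $1_A\mu_h$. Set $\ell^-_c=0$ if this flow is already extinct.

Both depend only on $h|_A$, and $\ell_c^-\le\ell_c\le\ell_c^+$. By Theorem 1.5, almost surely $\ell_c^\pm/\ell_c\to1$, uniformly over rectifiable paths in $A_1$.

We indicate the field in square brackets when it is not $h$. The flow starting with $\mu_{h+c}$ equals $g(t)/t$ at time one. So for constant $b$,
$$\ell_c[h+b]=e^{\xi b}\ell_{c+b},\qquad\text{and}\qquad e^{\xi c}\ell_c\text{ is nondecreasing in }c.\tag{4.1}$$
The same holds for $\ell_c^\pm$. Conformal invariance and the comparison principle give, for paths $P$ in $A$,
$$\begin{gathered}\ell(z+rP)=S\,\ell[h^{z,r}](P),\\ S\,\ell^-_{c+H}[h^{z,r}](P)\ \le\ \ell_c(z+rP)\ \le\ S\,\ell^+_{c+H}[h^{z,r}](P).\end{gathered}\tag{4.2}$$
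If $z+rA\subset A$, then $\ell_c$ in (4.2) can be replaced by either of $\ell_c^\pm$.

### 4.2. Nets and comparison events

A *net* is a finite collection of paths with connected union. Its length is the sum of their lengths. A net *encloses* every point that is not in the unbounded component of its complement. A *chain* is a finite sequence of nets in which consecutive members enclose a common point.

**Lemma 4.1.** *Every chain has a subfamily with connected union, such that each point enclosed by a member of the chain is enclosed by a member of the subfamily.*

*Proof.* Write $N\prec N'$ if $N$ lies in a bounded component of $\mathbb C\setminus N'$. This is a strict partial order, and $N'$ then encloses everything that $N$ does. Two disjoint nets that enclose a common point are comparable.

Replace each member of the chain by a maximal member equal to it or above it. Consecutive members still enclose a common point. Being maximal, they must intersect. ∎

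A *crossing* is a path that joins the two long sides of $[\frac3{20},\frac4{20}]\times[-\frac4{20},\frac4{20}]$ within that rectangle, or that does the same in a rotation of the rectangle about the origin by a multiple of $\pi/2$. Every path from $W_1$ to $\partial W_4$ contains a crossing.

Fix $C_0\ge10$ so large that the following event $G$ has probability at least $1-p_0/2$.

* Every path in $A_1$ of diameter at least $\frac1{20}$ has $\ell$-length at least $2/C_0$.
* The rectangle $[\frac9{20},\frac{10}{20}]\times[-\frac{11}{20},\frac{11}{20}]$ and its three rotations each contain a path of $\ell$-length at most $C_0/8$ joining the short sides.

We treat upper and lower bounds together. Given a sign, a level $c$ and $\Lambda>0$, write
$$(\lambda_1,\lambda_2)=(\ell,\ \Lambda^{-1}\ell_c^+)\ \text{ for the sign }+,\qquad(\lambda_1,\lambda_2)=(\Lambda\ell_c^-,\ \ell)\ \text{ for the sign }-.$$
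Let $E_c^\pm(\Lambda)$ be the event that the following both hold.

* Every crossing $J$ has $\lambda_1(J)\ge1/C_0$, and its two endpoints are enclosed by a net in $A_1$ of $\lambda_2$-length at most $\lambda_1(J)$.
* Some net in $A_1$ of $\lambda_2$-length at most $C_0$ encloses $W_4$.

Let $\mathcal S_c^\pm(\Lambda,\varepsilon)$ be the event that every path $P$ in $A_0$ is *shadowed* by a net $N$. By this we mean that $N$ lies within distance $\varepsilon$ of $P$, encloses both endpoints of $P$, comes within $\varepsilon$ of each endpoint, and satisfies $\lambda_2(N)\le\lambda_1(P)+\varepsilon$.

For $\varepsilon\le\min(1/C_0,1/100)$ we have
$$G\cap\mathcal S^\pm_c(\Lambda,\varepsilon)\subset E^\pm_c((1+C_0\varepsilon)\Lambda).\tag{4.3}$$
Indeed, $\lambda_1(J)\ge1/C_0$ follows from $G$, applied to $J$ for the sign $+$ and to the net shadowing $J$ for the sign $-$. The additive error is then at most $C_0\varepsilon\lambda_1(J)$. To enclose $W_4$, use the four paths in $G$ for the sign $-$, and the nets shadowing them for the sign $+$.

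### 4.3. Propagating a comparison

The important feature of the next lemma is the factor $1+C/R$. A fixed loss would accumulate under iteration and destroy the exact power law.

**Lemma 4.2.** *There are $R_0,C,\delta>0$ depending only on $\gamma$ such that the following holds for either sign. Suppose $R\ge R_0$ and*
$$\mathbb P[E_s^\pm(\Lambda)]\ge1-p_0\qquad\text{for all }s\in[s_0,s_0+R].\tag{4.4}$$
*Then for each $c\in[s_0+2R,s_0+6R]$, the event $\mathcal S_c^\pm((1+C/R)\Lambda,e^{-\delta R})$ has probability at least $1-e^{-\delta R}$.*

*Proof.* Apply Lemma 3.3 at level $c$. Take $\mathcal E_s=E_s^\pm(\Lambda)$ for $s\in[s_0,s_0+R]$, and the sure event for other $s$. Work on the event that the lemma provides.

Let $I_+$ and $I_-$ be the top and bottom quarters of $[s_0-c,s_0-c+R]\subset[-6R,-R]$. Put $S_\pm=e^{\xi\max I_\pm}$, so that $S_\pm\le e^{-\xi R}$.

Let $P:[0,T]\to A_0$ be a path of finite $\lambda_1$-length, parametrised by that length. Call a net *small* if it lies in a disc of radius $2e^{-\delta R}$ centred on $P$. Let $F[\tau,\tau']$ be the infimum of the total $\lambda_2$-length of chains of small nets whose first member encloses $P(\tau)$ and whose last member encloses $P(\tau')$. This function of intervals is subadditive. By Lemma 4.1, and after reducing $\delta$, it suffices to prove
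$$F[0,T]\le(1+C/R)T+CS_+.\tag{4.5}$$

Call an interval $J$ *cheap* if $F(J)\le|J|$. Let $(z,r)$ be one of the pairs that Lemma 3.3 provides for $w=P(\tau)$, with $H\in I_+\cup I_-$. Let $\tau^*$ be the next time at which $P$ reaches $\partial(z+rW_4)$, or $T$ if there is no such time. By (4.2) and the definition of $E^\pm$:

$(*)$ We have $F[\tau,\tau']\le C_0S$ for all $\tau'\in[\tau,\tau^*]$. If $\tau^*<T$, then $[\tau,\tau^*]$ contains a cheap interval of length at least $S/C_0$.

*A crude bound.* Apply $(*)$ repeatedly with $H\in I_-$, restarting each time from $\tau^*$. This gives
$$F[\tau,\tau']\le C_0^2(\tau'-\tau)+C_0S_-\qquad\text{for all }\tau\le\tau'.\tag{4.6}$$

*Covering by cheap intervals.* Put $\sigma_i=e^{\xi i}$, and let $\tau<T-C_0S_+$. Apply $(*)$ with $H\in I_+$. Either $[\tau,\tau+C_0S]$ is cheap, or it contains $[\tau,\tau^*]$ and hence a cheap interval of length at least $S/C_0$. So for at least $\theta_0R$ integers $i\in[\min I_+-1,\max I_+]$, the interval $[\tau,\tau+C\sigma_i]$ contains a cheap interval of length at least $\sigma_i/C_0$.

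Run through the integers $i$ of this range in decreasing order. At stage $i$, select a maximal family of closed cheap intervals of length at least $\sigma_i/C_0$ that are disjoint from each other and from those already selected. Write $i(J)$ for the stage at which $J$ is selected. Let $Z$ be the set of $\tau<T-C_0S_+$ that are never covered.

Take $\tau\in Z$ and one of its $\theta_0R$ integers $i$. By maximality, $[\tau,\tau+C\sigma_i]$ meets a selected interval $J$ with $i(J)\ge i$. Since $\tau\notin J$, the point $\tau$ lies within $C\sigma_i$ of the left endpoint of $J$. Integrating over $\tau$ gives
$$\theta_0R\,|Z|\le\sum_J\sum_{i\le i(J)}C\sigma_i\le C\sum_J|J|\le CT.$$

Each selected interval has length at least $e^{\xi R/2}S_-/C$, which bounds the number of gaps between them. Using (4.6) on the gaps, we obtain
$$F[0,T]\le T+C_0^2\Big(\frac{CT}R+C_0S_+\Big)+C_0S_-+Ce^{-\xi R/2}T .$$
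This implies (4.5). ∎

From now on, an error $o(1)$ in an inequality between distances is locally uniform as $c\to\infty$.

**Proposition 4.3.** *Suppose that (4.4) holds for some $s_0$ and some $R\ge R_0$. Put $\Lambda'=(1+C/R)\Lambda$, for a suitable $C=C(\gamma)$. Then almost surely*
$$\rho_c\le\Lambda'D+o(1)\ \text{ for the sign }+,\qquad D\le\Lambda'\rho_c+o(1)\ \text{ for the sign }-.$$

*Proof.* **Iteration.** Put $R_k=2^kR$ and $s_{k+1}=s_k+2R_k$. By Lemma 4.2 and (4.3), hypothesis (4.4) passes from $[s_k,s_k+R_k]$ to $[s_{k+1},s_{k+1}+R_{k+1}]$, at the cost of a factor $1+C/R_k$ in $\Lambda$. The $k$th application of the lemma gives shadowing for all $c\in[s_{k+1},s_{k+2}]$. Hence, with a new $\delta>0$,
$$\mathbb P[\mathcal S_c^\pm(\Lambda',e^{-\delta c})]\ge1-e^{-\delta c}\qquad\text{for large }c.\tag{4.7}$$
By Borel–Cantelli, along any fixed arithmetic progression these events eventually hold.

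**Reaching the endpoints.** A shadowing net may miss the endpoints of the path by $e^{-\delta c}$. For the sign $-$ this is harmless, because $D$ is continuous. For the sign $+$ we claim that almost surely, along the progression,
$$\sup\{\rho_c(x,y):x,y\in A_1,\ |x-y|\le e^{-\delta c}\}\to0.\tag{4.8}$$

By polynomial type and Part 4 of Theorem 2.1, there is a deterministic $k$ such that, with $m_1=\lceil kc\rceil$ and $c$ large, each disc of radius $4r_{m_1}$ centred in $A_1$ has $\rho_c$-diameter at most $Ce^{-\xi c}$.

Let $\mathcal E_s$ be the event that $W_4$ is enclosed by a net in $A_1$ of $\ell_s^+$-length at most $C'\max(1,e^{-\xi s})$. Given $\alpha<\frac12$, this has failure probability at most $p(\alpha)$ once $C'$ is large. For large $s$, this follows from (4.7) by shadowing four paths as in $G$. For the remaining $s$, it follows from (4.1).

Apply Lemma 3.2 with $n$ the largest integer such that $r_n\ge e^{-\delta c}$, and use Borel–Cantelli again. For $n\le m\le m_1$, each $w\in W_{13}$ has an index in $[m,(1+2\alpha)m]$ at which $\mathcal E$ holds. This gives a net in $B_{2r_m}(w)$ that encloses the disc of radius $r_m^{1+2\alpha}/10$ about $w$. Its $\ell_c$-length is at most
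$$C'\max(e^{-\xi a_1m},e^{-\xi c})\le C'e^{-\beta m},$$
where $\beta>0$ does not depend on $\alpha$.

Cover the segment $[x,y]$ by a chain of these nets. Use the index $m<m_1$ where the distance to $\{x,y\}$ lies in $[3r_m,3r_{m-1}]$, and use $m_1$ on the rest. At most $Cr_m^{-2\alpha}$ nets of index $m$ are needed, and only those of index $m_1$ can enclose $x$ or $y$. By Lemma 4.1,
$$\rho_c(x,y)\le CC'\sum_{m\ge n}r_m^{-2\alpha}e^{-\beta m}+Ce^{-\xi c}.$$
For small $\alpha$ this proves (4.8).

**Globalising.** Fix $\Lambda''>\Lambda'$. Use a fine progression and interpolate by (4.1). Almost surely, uniformly over paths $P$ in $A_0$ with endpoints $x$ and $y$, we have
$$\rho_c(x,y)\le\Lambda''\ell(P)+o(1),\qquad\text{respectively}\qquad D(x,y)\le\Lambda''\ell_c(P)+o(1).$$
By (4.1), these statements are unchanged when a constant is added to the field. The law of $h$ modulo constants is translation invariant. So the statements hold on all rational translates of $A_0$.

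Now let $x,y$ range over a compact set. Take a disc so large that the $D$-distance from the set to the boundary of the disc exceeds the $D$-diameter of the set. For the sign $+$, consider a $D$-geodesic from $x$ to $y$; it stays in the disc. For the sign $-$, consider a $\rho_c$-geodesic, stopped if it leaves the disc; its endpoints are at $D$-distance at least $D(x,y)$.

Cut the path each time it has moved a Euclidean distance $\frac1{20}$. Each piece lies in one of finitely many translates of $A_0$. Each piece except the last has endpoints whose $D$-distance is bounded below, so its error $o(1)$ can be absorbed in a factor $1+o(1)$. Sum over the pieces, and let $\Lambda''\downarrow\Lambda'$. ∎

**Corollary 4.4.** *There are deterministic constants $0<L\le U<\infty$ such that almost surely*
$$LD-o(1)\le\rho_c\le UD+o(1).\tag{4.9}$$

*Proof.* Take $R=R_0$, and take $s_0$ so large that $\ell_{s_0}^-\not\equiv0$ with probability at least $1-p_0/4$. On that event, the densities of $\ell^\pm_s$ have finite positive bounds on $A_1$, uniformly for $s\in[s_0,s_0+R]$. Also, the endpoints of crossings can be joined within $A_1$ by paths of uniformly bounded $\ell$-length. Together with $G$, this gives (4.4) for both signs once $\Lambda$ is large. ∎

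## 5. The proof of the main convergence theorem 1.1

Let $L$ be the largest and $U$ the smallest constant for which (4.9) holds almost surely. We must show that $L=U$. Suppose not, and fix $L'\in(L,U)$. We will show that $U$ can be lowered.

### 5.1. Shortcuts exist at every level

Write $D(\cdot,\cdot\,;V)$ for the infimum of the $\ell$-lengths of paths in $V$. A *shortcut at level $s$* is a crossing $J$, with endpoints $v_1,v_2$, such that
$$\ell_s^-(J)<L'D(v_1,v_2;A_1).$$

**Lemma 5.1.** *There is $p_1>0$ such that, for every $s$, a shortcut at level $s$ exists with probability at least $p_1$.*

*Proof.* Choose $R\ge R_0$ with $(1+C/R)/L'<1/L$. By Proposition 4.3 and the maximality of $L$, some $s'\in[s,s+R]$ has $\mathbb P[E^-_{s'}(1/L')]<1-p_0$. If $G$ holds and there is no shortcut at level $s'$, then $E^-_{s'}(1/L')$ holds. So a shortcut at level $s'$ exists with probability at least $p_0/2$.

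Fix $\varphi\in C_c^\infty(B_1)$ equal to 1 on $A$. By (4.1), $h$ has a shortcut at level $s'$ exactly when $h+(s'-s)\varphi$ has one at level $s$. Since $|s'-s|\le R$, the Cameron–Martin formula and the Cauchy–Schwarz inequality give the claim. ∎

### 5.2. Forcing geodesics through a shortcut

We now construct a local event $\mathcal E$ of failure probability at most $p(\frac14)$, and a finite set $\mathcal F$ of smooth nonpositive functions. Each function will make a shortcut inexpensive and will join its ends to $\partial W_8$ by two channels of almost no length. All choices are deterministic and independent of $s$.

**Locating a shortcut.** Put $w_0=\frac6{20}$. By Lemmas 3.1 and 5.1 there is $i_0$ such that, at any level, a shortcut occurs at some $(w_0,r_i)$ with $i\le i_0$, except with probability $\frac13p(\frac14)$. Such a shortcut $J$ crosses one of $4i_0$ fixed rectangles $\mathcal R$. We write $v_1,v_2$ for its endpoints, and
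$$\Theta=D(v_1,v_2;w_0+r_iA_1).$$

**A modulus of continuity.** Choose a nondecreasing function $\omega$, with $0<\omega(\eta)\le\eta$, so that except with probability $\frac13p(\frac14)$ the following hold for all $\eta\le\frac1{20}$.

(M1) Every path that meets $A_0$ and has diameter at least $\eta$ has $\ell$-length at least $\omega(\eta)$.

(M2) Any two points of $A_0$ at distance at most $\omega(\eta)$ are joined by a path whose $\ell$-length and diameter are at most $\eta$.

Chaining (M2) gives deterministic constants $C(\eta)$ and $C_1$ with two further properties.

(M3) Any two points of a compact connected set in $A_0$ are joined, within distance $\eta$ of that set, by a path of $\ell$-length at most $C(\eta)$.

(M4) Some loop in $W_{11}\setminus W_9$ of $\ell$-length at most $C_1$ encloses $W_9$.

By (M1), $\Theta\ge\Theta_0:=\omega(r_{i_0}/20)$. Put $k_0=\omega(\frac1{20})$. Choose $\zeta>0$ with
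$$\zeta\le k_0/10,\qquad\zeta\le r_{i_0}/100,\qquad10U\zeta\le(U-L')\Theta_0,$$
and set $\eta_0=\omega(\zeta)/10$.

**The channels.** Divide $\partial W_8$ and the long sides of the rectangles into closed segments of length at most $\eta_0$. A *configuration* consists of a rectangle $\mathcal R$, segments $\pi_1,\pi_2$ on its two long sides, and disjoint segments $\beta_1,\beta_2$ of $\partial W_8$.

For each configuration, fix two disjoint polygonal arcs in $W_8\setminus W_4$ that join $\beta_k$ to $\pi_k$, for $k=1,2$, and that meet $\partial W_8\cup\mathcal R$ only at their ends. Let $\Gamma_k$ be the union of $\beta_k$, $\pi_k$ and the arc between them.

There are finitely many configurations. So we can choose $\eta_1\in(0,\eta_0]$ such that in all of them:

* $\operatorname{dist}(\Gamma_1,\Gamma_2)\ge10\eta_1$;
* points of $\Gamma_k$ within $3\eta_1$ of $\mathcal R$ are within $\eta_0$ of $\pi_k$;
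* points of $\Gamma_k$ within $\eta_1$ of $\partial W_8$ are within $\eta_0$ of $\beta_k$.

Put $k_1=\omega(\eta_1)$, and note that $k_1\le k_0/100$.

**The functions.** Choose $b>0$ with $e^{-\xi b}C(\eta_1)\le k_1/10$. Put $\zeta_1=\min(e^{-\xi b}\zeta,k_1/20)$.

Given a configuration, let $T_0$ be the closed $2\eta_1$-neighbourhood of $\mathcal R$. For $k=1,2$, let $T_k$ be the closed $\omega(\zeta_1)$-neighbourhood of $\Gamma_k$. By (M2), every point of $T_k$ is within $D$-distance $\zeta_1$ of $\Gamma_k$.

Choose a smooth $f_0$, with values in $[-b,0]$ and support in $T_0$, that equals $-b$ within distance $\eta_1$ of $\mathcal R$. Choose a smooth $f_1\le0$ supported in $T_1\cup T_2$. By (M3), we can take $f_1$ so negative near $\Gamma_1\cup\Gamma_2$ that each $\Gamma_k$ has $D_{h+f_1}$-diameter at most $\zeta_1$.

Let $\mathcal F$ consist of the functions $f=f_0+f_1$, one for each configuration. They are supported in $\operatorname{int}W_9\setminus W_3$. Choose $C_2$ so that $(h,f)_\nabla\le C_2$ for all $f\in\mathcal F$, except with probability $\frac13p(\frac14)$.

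Finally, let $\mathcal E_s$ be the event that this bound holds, that (M1) and (M2) hold, and that at level $s-b$ a shortcut occurs at some $(w_0,r_i)$ with $i\le i_0$.

**Lemma 5.2.** *Suppose that $\mathcal E_s$ holds, with shortcut $J$. Suppose that $x_1,x_2\notin B_1$ are joined by a $D$-geodesic that meets $W_1$. Then there is $f\in\mathcal F$, with $f\le-b$ near $J$, such that every $D_{h+f}$-geodesic from $x_1$ to $x_2$ has a segment in $B_1$ whose endpoints $v_1',v_2'$ satisfy*
$$D_{h+f}(v_k,v_k')\le2e^{-\xi b}\zeta,\qquad D_{h+f}(v_1',v_2')\ge e^{-\xi b}(\Theta-4\zeta).$$

*Proof.* Let $\alpha_k=D(x_k,W_8)$, attained at $y_k\in\partial W_8$. By (M1),
$$D(x_1,x_2)\ge\alpha_1+\alpha_2+k_0.\tag{5.1}$$
So $D(y_1,y_2)\ge k_0$, and by (M2) any segments $\beta_k\ni y_k$ are disjoint. Take $\pi_k\ni v_k$, and let $f$ be the function for this configuration. Travelling through $y_1,v_1,v_2,y_2$ gives
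$$D_{h+f}(x_1,x_2)\le\alpha_1+\alpha_2+2\zeta_1+k_1/10\le\alpha_1+\alpha_2+k_1/5 .$$

By (5.1), every $D_{h+f}$-geodesic from $x_1$ to $x_2$ must meet $T_0\cup T_1\cup T_2$. Let $v_1'$ and $v_2'$ be its first and last points in that set. On the set we have $D(x_k,\cdot)\ge\alpha_k-\zeta_1$. Therefore
$$D(x_k,v_k')\le\alpha_k+k_1/4,\qquad D_{h+f}(v_1',v_2')\le3k_1/10.\tag{5.2}$$
In particular, the segment from $v_1'$ to $v_2'$ is too short to cross $W_{11}\setminus W_9$, so it lies in $B_1$.

We claim that $D(x_1,\cdot)\ge\alpha_1+k_1$ on $T_0\cup\Gamma_2$. At points whose distance from $\partial W_8$ is at least $\eta_1$, this follows from (M1). The other points are within $2\eta_0$ of $y_2$, and hence within $D$-distance $\zeta$ of $y_2$. For them the claim follows from (5.1).

Comparing with (5.2), we find that $v_1'\in T_1$. Similarly $v_2'\in T_2$. Hence $D_{h+f}(v_k,v_k')\le2\zeta_1$, which gives the first estimate.

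The segment contains a path from $T_1$ to $T_2$ on which $f_1=0$. Extend this at both ends to a path $P$ from $\Gamma_1$ to $\Gamma_2$, with
$$\ell[h+f_0](P)\le D_{h+f}(v_1',v_2')+2\zeta_1<k_1 .$$
By (M1), each piece of $P$ outside $T_0$ has diameter less than $\eta_1$. Since $P$ has diameter at least $10\eta_1$, it meets $T_0$, and so it stays within $3\eta_1$ of $\mathcal R$. Its ends are therefore within $2\eta_0$ of $v_1$ and $v_2$.

Join the ends to $v_1$ and $v_2$ using (M2). The resulting path stays within $\zeta$ of $\mathcal R$, and hence inside $w_0+r_iA_1$. As $f_0\ge-b$, we conclude that
$$\Theta\le2\zeta+e^{\xi b}\big(D_{h+f}(v_1',v_2')+2\zeta_1\big)\le4\zeta+e^{\xi b}D_{h+f}(v_1',v_2').\qquad∎$$

### 5.3. Counting the modifications

Fix distinct points $x_1,x_2\in\operatorname{int}W_{13}$, and set
$$X_c=UD(x_1,x_2)-\rho_c(x_1,x_2),\qquad Y=\min\{D(x_1,x_2),\ D(x_1,\partial W_{13})\}.$$

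**Lemma 5.3.** *There is $\varepsilon_0\in(0,U)$, independent of $x_1$ and $x_2$, such that $\mathbb P[X_c<\varepsilon_0Y]\to0$ as $c\to\infty$.*

*Proof.* Fix a large $n$. Consider the finitely many pairs $(z,r)$ such that $r=r_j$ for some $j\in(n,2n]$, the point $z$ lies in $\frac r{200}\mathbb Z^2$, and $B_r(z)\subset W_{13}\setminus\{x_1,x_2\}$. Put $\theta=e^{-\xi b}U\zeta$.

* A pair is *available* if $\mathcal E$ holds there at level $c$, and some $D$-geodesic from $x_1$ to $x_2$ meets $z+rW_1$.
* A pair is *marked* if every $D$-geodesic from $x_1$ to $x_2$ has a segment in $B_r(z)$ at whose endpoints $UD-\rho_c\ge\theta S(z,r)$.

In Steps 1–3, each $o(1)$ tends to zero almost surely as $c\to\infty$ with $n$ fixed. The constants $C$ do not depend on $n$, $c$, $x_1$ or $x_2$.

*Step 1: available pairs have large total weight.* Apply Lemma 3.2 with $\alpha=\frac14$, and fix a geodesic from $x_1$ to $x_2$. Consider its points in $W_{13}$ at distance more than $2r_n$ from $x_1$, $x_2$ and $\partial W_{13}$. With probability tending to one as $n\to\infty$, these points have total length at least $Y/2$.

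Each such point lies in $z+rW_1$ for at least $n/2$ available pairs. By (M4), the geodesic has length at most $C_1S$ in each of these squares. So outside an event of probability $\epsilon_n$, where $\epsilon_n\to0$ uniformly in $c$,
$$\sum_{\text{available}}S\ge\frac{nY}{4C_1},\qquad\text{and}\qquad S\le e^{-\xi a_1n}\ \text{ for every pair}.\tag{5.3}$$

*Step 2: marked pairs have small total weight.* The discs $B_r(z)$ can be divided into $Cn$ families of disjoint discs. For one family, cut a geodesic at the ends of the segments in the marked discs, and apply (4.9) to the remaining pieces. The triangle inequality gives $X_c\ge\theta\sum S-o(1)$, where the sum is over the marked discs of that family. Hence
$$\sum_{\text{marked}}S\le Cn\,X_c+o(1).\tag{5.4}$$

*Step 3: an available pair can be made marked.* Let $(z,r)$ be available. Take $f$ from Lemma 5.2 applied to $h^{z,r}$, and put $f_{z,r}=f((\cdot-z)/r)$ and $\tilde h=h+f_{z,r}$. The value of $S(z,r)$ is unchanged.

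Only finitely many functions $f_{z,r}$ occur. For each of them, the law of $h+f_{z,r}$ is equivalent to that of $h$. So (4.9) and Theorem 1.5 apply to all these fields simultaneously.

We use the same letters for the images of $J,v_k,v_k'$ in $B_r(z)$. Near $J$ we have $\mu_{\tilde h}\le\mu_{h-b}$. The comparison principle, Theorem 1.5, (4.1) and the definition of a shortcut give
$$\ell_c[\tilde h](J)\le(1+o(1))\,e^{-\xi b}\ell_{c-b}(J)\le e^{-\xi b}SL'\Theta+o(1).$$
Combine this with Lemma 5.2 and with (4.9) for $\tilde h$. We obtain
$$UD_{\tilde h}(v_1',v_2')-\rho_c[\tilde h](v_1',v_2')\ge e^{-\xi b}S\big((U-L')\Theta-8U\zeta\big)-o(1)\ge2\theta S-o(1).$$
So for large $c$, the pair is marked for $\tilde h$.

The modification has little effect on $X_c$ and $Y$:
$$Y[\tilde h]\ge Y-C_1S,\qquad X_c[\tilde h]\le X_c+UC_1S+o(1).\tag{5.5}$$
For the first inequality, divert a $D_{\tilde h}$-geodesic along the loop of (M4), between its first and last visits to that loop.

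For the second, take a $\rho_c[\tilde h]$-geodesic from $x_1$ to $x_2$. By (4.9) it stays in a fixed compact set. Outside the loop, the ratio of the two flows tends to 1, by Theorem 1.5. If the geodesic meets the loop, its first and last visits are at $\rho_c$-distance at most $UC_1S+o(1)$. Thus $\rho_c\le\rho_c[\tilde h]+UC_1S+o(1)$ at $(x_1,x_2)$. Since $D_{\tilde h}\le D$, (5.5) follows.

*Step 4: comparing the two sums.* Fix $\mathsf x,\mathsf y,\varepsilon>0$, and define
$$Z=\{X_c<\mathsf x,\ Y>\mathsf y\},\qquad Z'=\{X_c\le\mathsf x+\varepsilon,\ Y\ge\mathsf y-\varepsilon\},$$
$$\Phi_{z,r}(h)=\min(S,1)\,1_{Z'}\,1_{\{(z,r)\text{ is marked}\}} .$$
Take $n$ so large that the errors $C_1S$ and $UC_1S$ in (5.5) are less than $\varepsilon/2$ whenever (5.3) holds. Then, as $c\to\infty$,
$$\begin{aligned}\frac{n\mathsf y}{4C_1}\big(\mathbb P[Z]-\epsilon_n-o(1)\big)&\le\sum_{(z,r)}\sum_{f\in\mathcal F}\mathbb E\big[\Phi_{z,r}(h+f_{z,r});\ (h,f_{z,r})_\nabla\le C_2\big]\\&\le C\sum_{(z,r)}\mathbb E\,\Phi_{z,r}(h)\\&\le Cn(\mathsf x+\varepsilon)\,\mathbb P[Z']+o(1).\end{aligned}$$
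The first inequality is (5.3) together with Step 3. The second is the Cameron–Martin formula; its constant is uniform because the Dirichlet pairing is scale invariant. The third is (5.4) with bounded convergence.

By (4.9), the laws of $(X_c,Y)$ are tight as $c\to\infty$. Let $(X,Y)$ be any subsequential limit. Divide by $n$, and pass to the limit first in $c$, then in $n$, then in $\varepsilon$. This gives
$$\mathsf y\,\mathbb P[X<\mathsf x,\ Y>\mathsf y]\le C_3\,\mathsf x\,\mathbb P[X\le\mathsf x,\ Y\ge\mathsf y],$$
with $C_3$ independent of $x_1$ and $x_2$.

If $\mathsf x$ and $\mathsf y$ are not atoms of the laws of $X$ and $Y$, the two probabilities are equal. They must then vanish whenever $C_3\mathsf x<\mathsf y$. Hence $X\ge Y/C_3$ almost surely. Since $Y>0$, any $\varepsilon_0<\min(U,1/C_3)$ will do. ∎

### 5.4. Completing the proof

Fix $\varepsilon>0$. Once $x_1,x_2\in A_0$ are close enough, we have $Y=D(x_1,x_2)$. By (4.9), the functions $\rho_c$ are asymptotically equicontinuous, so an estimate for all pairs of points follows from one for a sufficiently dense finite set of pairs. By Lemma 5.3 and (4.9), the following therefore hold with probability tending to one as $c\to\infty$ and then $\eta\to0$.

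* We have $\rho_c\le(U-\varepsilon_0/2)D$ for all pairs of points in $A_0$ at Euclidean distance exactly $\eta$.
* Every $\rho_c$-geodesic between points of $A_0$ at distance at most $\eta$ has Euclidean diameter at most $\varepsilon$ and $\ell_c$-length at most $\varepsilon U/4$.

Given a path in $A_0$, cut it each time it has moved a distance $\eta$, and replace the pieces by $\rho_c$-geodesics. Since $\ell_c^+/\ell_c\to1$ on $A_1$, this shows that
$$\mathbb P[\mathcal S_c^+(U-\varepsilon_0/3,\varepsilon)]\to1\qquad\text{as }c\to\infty.$$

By (4.3), hypothesis (4.4) holds for the sign $+$ with $\Lambda=(1+C_0\varepsilon)(U-\varepsilon_0/3)$, on windows of arbitrarily large length $R$. For small $\varepsilon$ and large $R$, Proposition 4.3 now contradicts the minimality of $U$.

Thus $L=U$, and Theorem 1.1 holds with $\kappa=U$. ∎

## 6. General surfaces, the Brownian sphere and solitons in law

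*Proof of Theorem 1.2.* Let $\Omega$ be the set of fields for which Theorem 1.1 and the almost sure facts of Section 3.1 hold. By (4.1), the conclusion of Theorem 1.1 also holds for $h'+b$ whenever $h'\in\Omega$ and $b$ is a constant.

Fix $\varepsilon>0$ and a point of $M$. Choose a chart $V$ about the point in which the surface is described by $h'+f$, with $h'\in\Omega$ and $|f-b|\le\varepsilon$ for some constant $b$. By the comparison principle and Theorem 1.5, on compact subsets of $V$ the flow $g(t)$ lies between the whole-plane flows of $h'+b-\varepsilon$ and $h'+b+\varepsilon$, up to factors $1+o(1)$.

Apply Theorem 1.1 to those two flows. For small $t$, minimising paths between points near the centre of the chart stay in a fixed compact subset of $V$. On a neighbourhood of the centre we thus obtain
$$e^{-2\xi\varepsilon}\kappa D-o(1)\le t^{1/d_\gamma-1/2}d_{g(t)}\le e^{2\xi\varepsilon}\kappa D+o(1).$$

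Since $D$ is a complete and locally compact length metric, its closed bounded sets are compact. Cutting paths as at the end of the proof of Proposition 4.3 extends the inequalities to every compact subset of $M\times M$. Now let $\varepsilon\downarrow0$. ∎

Away from their marked points, the fields of the quantum sphere and the $\gamma$-quantum cone are locally a free field plus a continuous function, under an absolutely continuous change of law [AHS, DMS]. At a marked point there is an additional singularity $-\gamma\log|z|$. This is exactly how $h$ appears from a point sampled from $\mu_h$ [DS, Section 3.3]. Both surfaces are therefore locally $\gamma$-Liouville.

*Proof of Corollary 1.3.* By [MS] and [GM], the Brownian sphere is the unit area $\sqrt{8/3}$-quantum sphere, up to a deterministic scaling of distances. Theorem 1.2 gives the limit as $t\downarrow0$, because $\frac1{d_\gamma}-\frac12=-\frac14$. The limit as $t\uparrow\frac1{8\pi}$ is the theorem of Hamilton and Chow [Ha, Ch], applied from any positive time. ∎

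*Proof of Corollary 1.4.* Adding a constant to the field of the quantum cone does not change its law as a pointed quantum surface [DMS, Proposition 4.13]. The total area and the distance from the origin to infinity are positive and have scale-invariant laws, so both are infinite. Hence the flow exists for all time and $D$ is complete.

The flow starting with $\mu/t$ equals $g(t)/t$ at time one. By uniqueness and conformal invariance of the flow, $(\mathbb C,g(t)/t,0)$ has the same law as $(\mathbb C,g(1),0)$.

Taking $t=R^{-d_\gamma}$, we find that $(\mathbb C,R^{-1}d_{g(1)},R^{-d_\gamma}\mu_{g(1)},0)$ has the same law as
$$(\mathbb C,\ t^{1/d_\gamma-1/2}d_{g(t)},\ \mu_{g(t)},\ 0).$$
By Theorem 1.2 and the weak convergence of $\mu_{g(t)}$ to $\mu$, this converges almost surely to $(\mathbb C,\kappa D,\mu,0)$. ∎
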